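\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\dd}{\mathrm d}

\newtheorem*{mt}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title{Ergodicity and mixing of the infinite classical gas\\ in one and two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Newtonian dynamics of infinitely many particles in a Gibbs state. We first prove an abstract criterion: a measure-preserving flow is mixing if its trajectories can be steered to their own spatial translates by a small change of the law of the initial point. We then apply it to gases with finite-range interaction, the control being a localised Galilean boost. At any temperature and activity, a spatially ergodic state on the line or in a channel is mixing of all orders in time. In the plane, it is weakly mixing, and hence ergodic, for smooth potentials and for hard discs. The proof includes an almost linear bound for the spread of perturbations in a hard-disc gas of arbitrary activity.
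\end{abstract}

\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

An infinite system of Newtonian particles in thermal equilibrium defines a measure-preserving flow. These flows were constructed in the 1970s, and their ergodicity has been a basic open question since then; see the surveys~\cite{GLA75,DSS89}. The aim of this paper is to answer it in dimensions one and two.

We consider particles of unit mass in $M=\R^d\times\T^m$, where $d\in\{1,2\}$ and $\T^m$ is a flat torus of dimension $m\ge0$. This covers the line and the plane, as well as channels and slabs with periodic cross-section. The particles either obey the equations
\begin{equation}\label{newton}
\dot q_i=p_i,\qquad \dot p_i=-\sum_{j\ne i}\nabla\Phi(q_i-q_j),
\end{equation}
with a stable potential $\Phi$ of finite range, or are hard spheres colliding elastically. Let $\mu$ be a translation-invariant Gibbs measure with any temperature and activity, subject to the usual moment bounds, and let $S_t$ be the time evolution, which preserves~$\mu$. Section~\ref{s2.1} contains the definitions, and Section~\ref{s3.1} gives the exact form of the following result.

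\begin{mt}
Assume that $\mu$ is ergodic under spatial translations.
\begin{itemize}
\item[\bf(a)] If $d=1$, then $(S_t,\mu)$ is mixing of all orders.
\item[\bf(b)] If $d=2$, and either $\Phi\in C^2$ or the particles are hard spheres, then $(S_t,\mu)$ is weakly mixing. In particular, it is ergodic.
\end{itemize}
\end{mt}

For instance, time averages coincide with ensemble averages in every pure phase of the hard-disc gas in the plane.

Earlier results on this problem rely on an explicit description of the motion of all, or all but one, of the particles. Strong mixing properties were established for the ideal gas by Volkovysskii and Sinai~\cite{VS71}, for hard rods by Sinai~\cite{Sin72a} and by Aizenman, Goldstein, and Lebowitz~\cite{AGL75}, and for harmonic crystals by Lanford and Lebowitz~\cite{LL75}. The papers~\cite{GLR82,BPPSS85} treat one heavy particle interacting with an ideal gas. For general lattice systems, Ampelogiannis and Doyon~\cite{AD23} proved ergodicity along almost every ray in space-time, which leaves the time direction undecided. We know of no earlier proof of ergodicity for hard discs at any positive density, or for~\eqref{newton} with a non-zero smooth potential of finite range.

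One step of our argument resembles Shirikyan's proof that controllability implies mixing~\cite{Shi21}. There, a control that brings two trajectories closer is realised as a shift of the noise, and its price is the distance between the law of the noise and its image under the shift. A Hamiltonian system has no noise and no contraction. However, its Maxwellian initial velocities can serve as the noise, and a displacement can replace the contraction. Let us add a small vector $v$ to the velocities of all particles that can influence the origin before time~$T$. By Galilean invariance, the configuration seen at time $T$ moves by $Tv$, while the one seen at time zero hardly changes. About $T^d$ particles are involved, so the price is about $|v|T^{d/2}$.

For $d=1$, any fixed displacement is therefore asymptotically free, and spatial ergodicity turns into temporal mixing. The case $d=2$ is critical, and we add up the contributions of all dyadic time scales. This works only if perturbations travel not much farther than $T\sqrt{\log T}$ in time~$T$. Proving such a bound for hard discs is the main technical step.

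Several ingredients have antecedents. Narnhofer and Thirring~\cite{NT90} used Galilean invariance to obtain clustering in time for a Fermi system in the tracial state, which, unlike a Gibbs state, is invariant under boosts. The summation over scales is a dynamical counterpart of the Mermin--Wagner argument~\cite{Mer68,FP81,Ric07}. The decomposition into clusters is due to Sinai~\cite{Sin72b}, and the iteration used for smooth potentials follows~\cite{Lan75,MPPT78}. Our renormalisation for hard discs resembles those used for random walks in dynamic environments~\cite{BHT20}.

The method does not apply to $d\ge3$. For $d=2$, it gives neither strong mixing nor a result for singular potentials other than hard spheres. Note also that we study a given Gibbs measure and do not classify the stationary measures.

Section~\ref{s1} contains the abstract criterion. In Section~\ref{s2}, we describe the particle system and compare solutions that initially coincide in a large ball. The main result is proved in Section~\ref{s3}, and some equilibrium estimates are collected in the appendix.

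\subsubsection*{Notation}
We write $B(x,r)$ for the closed ball in $\R^d$, and $B_r=B(0,r)$. For $q\in M$, we denote by $\bar q$ its projection to $\R^d$ and by $|q|$ its distance to the origin. A particle is said to be \emph{in} $U\subset\R^d$ if $\bar q\in U$; the number of such particles is $N(U)$, and $|U|$ is the volume of $U\times\T^m$. The symbols $\E$ and $\|\cdot\|_p$ denote the integral and the $L^p$ norm with respect to~$\mu$. All measures are completed. The letters $C,c$ stand for positive numbers independent of the large parameter~$T$.

\section{Mixing for measure-preserving flows}\label{s1}

\subsection{Description of the model}
Let $(\Omega,\mu)$ be a standard probability space with two commuting, measurable, measure-preserving group actions $\{S_t,t\in\R\}$ and $\{\tau_a,a\in\R^d\}$. We set
$$
U_tf=f\circ S_t,\qquad f^a=f\circ\tau_a .
$$
Both groups are strongly continuous in $L^2$. The flow is \emph{mixing of all orders} if, for any $k\ge2$ and $f_1,\dots,f_k\in L^\infty$,
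\begin{equation}\label{mix}
\E\prod_{i=1}^kU_{t_i}f_i\to\prod_{i=1}^k\E f_i\quad\text{as }\min_{i\ne j}|t_i-t_j|\to\infty .
\end{equation}
It is \emph{weakly mixing} if the group $U_t$ has no non-constant eigenfunctions.

\medskip
\underline{\it Controllability to translates}.
Let $J(T)\ge1$ be a function. We say that the flow is \emph{controllable to translates with cost $J$} if there is a set $\cA$ of bounded real functions, dense in the real space $L^2$, with the following property. For every large $T$ and every $v\in\R^d$ with $|v|^2J(T)\le1$, there is a measurable map $\Psi=\Psi_{T,v}:\Omega\to\Omega$ such that $\Psi_*\mu$ has a density $\rho$ with respect to~$\mu$, and
\begin{align}
\|\rho-1\|_2&\le|v|\sqrt{J(T)},\label{cost}\\
\bigl\|(U_tf^a)\circ\Psi-U_tf^{a+tv}\bigr\|_1&\le C_f\bigl(|v|+T^{-1}\bigr)\label{track}
\end{align}
for all $f\in\cA$, $|a|\le1$, and $0\le t\le T$.

\medskip
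We shall use~\eqref{cost} through its consequence
\begin{equation}\label{price}
|\E(H\circ\Psi)-\E H|\le|v|\sqrt{J(T)}\,\|H\|_2,\qquad H\in L^\infty .
\end{equation}

\subsection{Mixing and weak mixing}
The next result plays the role that Theorem~1.1 of~\cite{Shi21} has for dissipative systems.

\begin{theorem}\label{t1}
Let the action $\tau$ be ergodic, and let the flow be controllable to translates with cost~$J$.
\begin{itemize}
\item[\bf(a)] If $J(T)=o(T^2)$, then the flow is mixing of all orders.
\item[\bf(b)] If $J(T)=O(T^2\log T\log\log T)$, then the flow is weakly mixing.
\end{itemize}
\end{theorem}

\begin{proof}
In case~(a), we use the control to replace an observable at a late time by its spatial average. In case~(b), we show that a non-constant eigenfunction would force time averages to fluctuate on every dyadic scale by more than the spectral theorem permits.

\medskip
{\it Step 1: Two observables}. Assume that $J(T)=o(T^2)$. Let $f,g\in\cA$ and $R\ge1$, and denote by $M_Rg$ the average of $g^a$ over $a\in[0,R]^d$. If $dR^2J(T)\le T^2$, we can apply~\eqref{price} and~\eqref{track} with $H=f\,U_Tg$ and $v=a/T$. This gives
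$$
|\E(f\,U_Tg)-\E(f\,U_Tg^a)|\le CR\sqrt{J(T)}/T .
$$
Averaging in $a$, we obtain
\begin{equation}\label{two}
|\E(f\,U_Tg)-\E f\,\E g|\le CR\sqrt{J(T)}/T+\|f\|_2\|M_Rg-\E g\|_2,
\end{equation}
where $C$ does not depend on~$R$. Let $T\to\infty$ and then $R\to\infty$. The mean ergodic theorem for $\tau$ and the density of $\cA$ imply~\eqref{mix} for $k=2$.

It follows that $\tau$ is weakly mixing. Indeed, its eigenspaces are one-dimensional by ergodicity, and they are invariant under~$U_t$. An eigenfunction $\varphi$ of $\tau$ thus satisfies $|\E(\bar\varphi\,U_t\varphi)|=\|\varphi\|_2^2$ for all~$t$. The left-hand side tends to $|\E\varphi|^2$, so $\varphi$ is constant.

\medskip
{\it Step 2: Higher orders}. Suppose that~\eqref{mix} holds for fewer than $k$ functions. Approximating the functions one at a time, we may assume that $f_i\in\cA$. It suffices to consider sequences of times for which $0=t_1<\dots<t_k=T$ and $t_i/T\to s_i$. The sets $I=\{i:s_i=0\}$ and $I'=\{i:s_i>0\}$ are both non-empty. Put
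$$
F=\prod_{i\in I}U_{t_i}f_i,\qquad G_a=\prod_{i\in I'}U_{t_i}f_i^{s_ia},\qquad \gamma=\prod_{i\in I'}\E f_i .
$$
For a fixed $a$, inequalities~\eqref{price} and~\eqref{track} with $v=a/T$, together with the strong continuity of~$\tau$, show that
$$
\E\prod_{i=1}^kU_{t_i}f_i=\E(FG_a)+o(1).
$$
By dominated convergence, the same holds with $G_a$ replaced by its average $G$ over $[0,R]^d$. The induction hypothesis gives
$$
\E F\to\prod_{i\in I}\E f_i,\qquad \E G_a\to\gamma,\qquad
\E(G_aG_b)\to\prod_{i\in I'}\E\bigl(f_i^{s_ia}f_i^{s_ib}\bigr).
$$
Hence $\|G-\gamma\|_2$ converges to the distance $\e_R$, in $L^2(\mu^{\otimes I'})$, between $\gamma$ and the average of $\bigotimes_{i\in I'}f_i^{s_ia}$ over $[0,R]^d$. The upper limit of the difference of the two sides of~\eqref{mix} is therefore at most $C\e_R$ in absolute value. Finally, the product of the weakly mixing actions $a\mapsto\tau_{s_ia}$, $i\in I'$, is ergodic, so that $\e_R\to0$ as $R\to\infty$. This proves~(a).

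\medskip
{\it Step 3: Upper bound for fluctuations}. We turn to~(b). Fix $\lambda\in\R$, and let $P$ be the orthogonal projection to the space of those $g\in L^2$ for which $U_tg=e^{i\lambda t}g$ for all~$t$. For a bounded function $w$ on $[0,2]$, set
$$
A_T^wg=\int_0^2w(s)e^{-i\lambda Ts}U_{Ts}g\,\dd s,\qquad \hat w(y)=\int_0^2w(s)e^{isy}\dd s .
$$
In the spectral representation of $U_t$, the operator $A_T^w$ is multiplication by $\hat w(T(\theta-\lambda))$. Consequently,
\begin{equation}\label{vn}
A_T^wg\to\hat w(0)Pg\quad\text{in $L^2$ as $T\to\infty$}.
\end{equation}
Take $w=\frac12I_{[0,2]}-I_{[0,1]}$ and $Z_T=A_T^wg$. Since $|\hat w(y)|\le C\min(|y|,|y|^{-1})$, the sum $\sum_j|\hat w(2^jy)|^2$ is bounded uniformly in~$y$. We arrive at the classical square function estimate
\begin{equation}\label{square}
\sum_{j\ge1}\|Z_{2^j}\|_2^2\le C\|g\|_2^2 .
\end{equation}

{\it Step 4: Lower bound for fluctuations}. Let $g=\int\psi(a)f^a\dd a$, where $f\in\cA$ and $\psi$ is a real smooth function supported in~$B_1$. Such functions are dense in the real space~$L^2$, and $a\mapsto g^a$ is a smooth map to~$L^\infty$. Fix a unit vector $\mathbf e\in\R^d$, and let $g'$ be the derivative of this map at zero in the direction~$\mathbf e$. It has the same form as~$g$, and both functions satisfy~\eqref{track} with $a=0$. Put
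$$
W_T=A_T^{sw(s)}g',\qquad G_T=A_T^{I_{[0,1]}}g'.
$$
The functions $Z_T,W_T,G_T$ are uniformly bounded. By~\eqref{vn}, they converge in $L^2$ to $0$, $\frac12Pg'$, and $Pg'$, respectively.

Let $\e=T^{-1/2}$, $v=\e\,\mathbf e/T$, and $\Psi=\Psi_{2T,v}$; this map is defined for large~$T$. For $0\le s\le2$, we have $g^{Tsv}=g+\e sg'+O(\e^2)$ and $(g')^{Tsv}=g'+O(\e)$ in~$L^\infty$. It follows from~\eqref{track} that
$$
Z_T\circ\Psi=Z_T+\e W_T+R_1,\qquad G_T\circ\Psi=G_T+R_2+R_3,
$$
where $\|R_1\|_1+\|R_3\|_1\le C\e^2$ and $\|R_2\|_\infty\le C\e$. For $H=Z_T\overline{G_T}$, we obtain
$$
\E(H\circ\Psi)-\E H=\e\,\E\bigl(W_T\overline{G_T}\bigr)+O\bigl(\e\|Z_T\|_1+\e^2\bigr)
=\e\bigl(\tfrac12\|Pg'\|_2^2+o(1)\bigr).
$$
Since $\|H\|_2\le C\|Z_T\|_2$, inequality~\eqref{price} now gives
$$
\tfrac12\|Pg'\|_2^2+o(1)\le CT^{-1}\sqrt{J(2T)}\,\|Z_T\|_2 .
$$
If $Pg'\ne0$, then $\|Z_{2^j}\|_2^2\ge c/(j\log j)$ for large~$j$, which contradicts~\eqref{square}. Thus $Pg'=0$ for every direction~$\mathbf e$. As $P$ commutes with translations, the map $a\mapsto(Pg)^a$ has zero derivative. The function $Pg$ is therefore $\tau$-invariant and hence constant. By density, the range of $P$ consists of constants, for every~$\lambda$.
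\end{proof}

\section{Dynamics of infinitely many particles}\label{s2}

\subsection{Gibbs measures and equilibrium dynamics}\label{s2.1}
Let $\Phi:M\to(-\infty,+\infty]$ be an even function vanishing for $|q|\ge1$. We assume that it is stable: there is $b\ge0$ such that the energy $\sum_{i<j}\Phi(q_i-q_j)$ of any $k$ points is at least~$-bk$. Three types of interaction are allowed.
\begin{itemize}
\item \emph{Smooth potentials}: $\Phi\in C^2(M)$.
\item \emph{Singular potentials}: $\Phi$ is continuous with values in $(-\infty,+\infty]$ and is $C^2$ on the set where it is finite.
\item \emph{Hard spheres}: $\Phi=+\infty$ for $|q|<1$, and the periods of $\T^m$ exceed~$2$.
\end{itemize}

The phase space $\Omega$ consists of the configurations $X=\{(q_i,p_i)\}$ in $M\times\R^{d+m}$ with finitely many particles in each ball, and $\tau_a$ adds $a$ to every~$\bar q_i$. A probability measure $\mu$ on $\Omega$ is a \emph{Gibbs measure} with activity $z>0$ and inverse temperature $\beta>0$ if it has two properties. First, given the positions, the velocities are independent centred Gaussian vectors with covariance $\beta^{-1}I$. Second, given the positions outside a bounded set~$U$, the law of the positions in $U$ is proportional to $\sum_k\frac{z^k}{k!}e^{-\beta H_U}\dd q_1\cdots\dd q_k$, where $H_U$ is the energy of all pairs with at least one particle in~$U$.

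We call a Gibbs measure \emph{regular} if it is translation invariant, its $k$-point correlation functions of positions are bounded by $\xi^k$ for some $\xi>0$, and, except for hard spheres,
\begin{equation}\label{force}
\E\sum_{\bar q_i\in B_1}\sum_{j\ne i}|\nabla\Phi(q_i-q_j)|<\infty .
\end{equation}
The bound on correlation functions holds with $\xi=z$ if $\Phi\ge0$. It also holds for every tempered Gibbs measure of a superstable finite-range potential in Euclidean space~\cite{Rue70}. It implies~\eqref{force} for smooth potentials, and in all cases it gives
\begin{equation}\label{ruelle}
\E\,e^{N(U)}\le\sum_{k\ge0}\frac{((e-1)\xi|U|)^k}{k!}\le e^{2\xi|U|}.
\end{equation}

By a \emph{motion} we mean a family of trajectories $(q_i(t),p_i(t))$, $t\ge0$, such that each ball is visited by finitely many particles in any bounded time interval, and the equations of motion hold. For potentials, this means that the pair energies stay finite and~\eqref{newton} is satisfied. For hard spheres, it means that each particle moves freely between elastic binary collisions, which are finite in number on bounded intervals; velocities are taken right-continuous. A motion of finitely many particles is determined by its initial state. For $v\in\R^d$, the \emph{boost} $(q_i(t)+tv,p_i(t)+v)$ of a motion is again a motion.

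An \emph{equilibrium dynamics} is a measurable flow $S_t$ that preserves~$\mu$, commutes with translations, and is such that $t\mapsto S_tX$ is given by a motion for almost every~$X$. In Euclidean space, it exists for every Gibbs measure of hard spheres~\cite{Ale76} and for tempered Gibbs measures of smooth superstable potentials of finite range~\cite{Lan75,MPP75}; see~\cite{Sin72b,PPT76} for singular potentials. Our results apply to any flow that satisfies this definition, and we use nothing about its construction.

Given $T$ and $V\ge1$, we say that a motion is \emph{tame} if, for $0\le t\le2T$, the particles in $B_{T^2}$ have speed at most~$V$, and each unit ball contained in $B_{T^2}$ holds at most $V^2$ particles. The next lemma is proved in Section~\ref{s4.1}.

\begin{lemma}\label{tame}
Let $S_t$ be an equilibrium dynamics for a regular Gibbs measure. For any $A>0$ there is $K>0$ such that the following holds for large $T$ and $V=K\sqrt{\log T}$. There is a set $\cG$ with $\mu(\cG)\ge1-T^{-A}$ such that, for $X\in\cG$, the motion $S_tX$ and all its boosts with $|v|\le1$ are tame.
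\end{lemma}

From now on, $V=K\sqrt{\log T}$ and $T$ is large.

\subsection{Dependence on remote particles}
Two configurations are \emph{$\e$-close on $U$} if there is a bijection between subsets of them, containing all their particles in~$U$, that changes positions and velocities by at most~$\e$.

\begin{proposition}\label{smooth}
Let $\Phi$ be smooth. There is $C>0$ such that, if two tame motions coincide on $B_{CVT}$ at time zero, then they are $e^{-T}$-close on $B_T$ for $0\le t\le T$.
\end{proposition}

\begin{proof}
Let $\ell=CVT\le T^2$ and $Q_j(t)=B_{\ell-j-Vt}$. By the bound on speeds, a particle that is in $Q_j(t)$ at time $t$ was in $Q_j(s)$ at each time $s\le t$. In particular, it starts in $B_\ell$ and has a counterpart in the other motion. Denote the two trajectories by $q_i,q_i'$, and lift them to $\R^{d+m}$ with a common initial point. Let $u_j(t)$ be the maximum of $\min(1,|q_i(t)-q_i'(t)|)$ over those $i$ for which at least one of the two particles is in~$Q_j(t)$, an empty maximum being zero.

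Take such an index $i$ with $j\ge2$, and a time $s\le t$ at which $|q_i-q_i'|\le1$. Both particles are then in $Q_{j-1}(s)$. At most $2V^2$ indices contribute to the forces acting on them, and each of these indices is counted in $u_{j-2}(s)$. Since $\nabla\Phi$ is bounded and Lipschitz, we get
\begin{equation}\label{acc}
|\dot p_i(s)-\dot p_i'(s)|\le C_1^2V^2u_{j-2}(s),
\end{equation}
where $C_1\ge1$ depends only on~$\Phi$. Integrate twice, up to $t$ or up to the first time when $|q_i-q_i'|=1$ if that comes earlier. This yields
$$
u_j(t)\le C_1^2V^2\int_0^t(t-s)u_{j-2}(s)\,\dd s .
$$
As $u_0\le1$, for $n=\lceil4C_1VT\rceil$ and $t\le T$ we obtain
$$
u_{2n}(t)\le\frac{(C_1VT)^{2n}}{(2n)!}\le e^{-2n}\le e^{-8T}.
$$
By~\eqref{acc}, the velocities of the pairs counted in $u_{2n+2}(t)$ differ by at most $C_1^2V^2Te^{-8T}\le e^{-T}$. It remains to choose $C$ so large that $Q_{2n+2}(T)\supset B_T$.
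\end{proof}

For the other interactions, we use clusters. Fix $h\in(0,1]$ and set $\delta=h/V$. Two particles are \emph{linked} if their distance is at most $1+2h$. A \emph{chain} of a configuration $X$ from $y\in\R^d$ to $y'\in\R^d$ is a sequence
$$
y,\ \bar q_1,\ \dots,\ \bar q_j,\ y',\qquad j\ge0,
$$
in which consecutive points are at distance at most~$3$, and $q_1,\dots,q_j$ are particles of~$X$, each linked to the next. Let $\cN(\Gamma;X)$ be the set of endpoints of the chains starting in $\Gamma\subset\R^d$. It contains~$\Gamma$. For a motion $X(t)$ and an integer $k\ge0$, define the \emph{domain of dependence} $\cD_k(\Gamma)=\Gamma_0$ by the backward recursion
\begin{equation}\label{domain}
\Gamma_k=\Gamma,\qquad \Gamma_i=\cN\bigl(\Gamma_{i+1};X(i\delta)\bigr),\quad 0\le i<k .
\end{equation}
Thus $y'\in\cD_k(\{y\})$ if and only if $y$ is joined to $y'$ by successive chains of $X((k-1)\delta),\dots,X(0)$. We call their concatenation a \emph{$k$-path}. Its steps have length at most~$3$. Since $(y,y)$ is always a chain, any point of a $k$-path is itself joined to the endpoint by a $k$-path.

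\begin{proposition}\label{cluster}
Let $X(t)$ and $Y(t)$ be tame motions that coincide on $U\subset B_{T^2}$ at time zero, and let $k\delta\le2T$. If the set $\cD_k(\Gamma)$ for $X$ is contained in~$U$, then it equals the corresponding set for~$Y$, and $X(t)=Y(t)$ on $\Gamma$ for $0\le t\le k\delta$.
\end{proposition}

\begin{proof}
Let first $k=1$, and let $\cC$ be the finite set of particles of $X(0)$ that lie on chains starting in~$\Gamma$. The set $\cN(\Gamma;X(0))\subset U$ contains the balls of radius $3$ around the points of $\Gamma$ and around the projections of these particles. Hence the chains starting in $\Gamma$ are the same for $X(0)$ and~$Y(0)$.

Consider either motion on $[0,\delta]$. A particle $q_i\in\cC$ stays within distance $h$ of~$q_i(0)$. A particle outside $\cC$ starts farther than $1+2h$ from~$q_i(0)$, and its speed is at most $V$ whenever that distance is at most~$3$. It therefore stays farther than $1+h$ from $q_i(0)$ and does not interact with~$q_i$. For the same reason, it does not reach~$\Gamma$. So $\cC$ evolves as an isolated finite system in both motions and contains all the particles that visit~$\Gamma$. This proves the claim for $k=1$. In general, we apply it successively to $\Gamma_1,\dots,\Gamma_k$ in~\eqref{domain}, with $U$ replaced by $\Gamma_0,\dots,\Gamma_{k-1}$.
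\end{proof}

\section{Ergodicity and mixing for the infinite gas}\label{s3}

\subsection{Main result}\label{s3.1}
A \emph{cylinder function} is a bounded Lipschitz function of finitely many sums $\sum_i\varphi(q_i,p_i)$, where each $\varphi$ is Lipschitz and has compact support. These functions are dense in~$L^2$.

\begin{theorem}\label{t3}
Let $\mu$ be a regular Gibbs measure that is ergodic under translations, with any $z,\beta>0$, and let $S_t$ be an equilibrium dynamics for it.
\begin{itemize}
\item[\bf(a)] If $d=1$, then $S_t$ is mixing of all orders for each of the three types of interaction. Moreover, if $f,g$ are cylinder functions and $a\mapsto\E(gg^a)-(\E g)^2$ is integrable on~$\R$, then
\begin{equation}\label{rate}
|\E(f\,U_tg)-\E f\,\E g|\le C_{f,g}\,t^{-1/6}(\log t)^{1/4},\qquad t\ge2 .
\end{equation}
\item[\bf(b)] If $d=2$, then $S_t$ is weakly mixing for smooth potentials and for hard spheres.
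\end{itemize}
\end{theorem}

Every Gibbs measure of hard discs in $\R^2$ is translation invariant~\cite{Ric07}, and hence regular. An extremal one has a trivial tail $\sigma$-algebra and is therefore ergodic under translations. We thus have the following result for the dynamics constructed in~\cite{Ale76}.

\begin{corollary}
For any activity and temperature, every extremal Gibbs measure of hard discs in $\R^2$ is ergodic and weakly mixing under the time evolution.
\end{corollary}

We shall derive Theorem~\ref{t3} from Theorem~\ref{t1}. The control is a boost of the particles in a ball $B_{\ell(T)}$, and its cost is proportional to the volume of that ball. The radius is given by the next proposition, which is proved in Section~\ref{s3.3}.

\begin{proposition}\label{cone}
In either case of Theorem~\ref{t3}, there are $A\ge3$ and $C>0$ with the following property. Let $V$ and $\cG$ be as in Lemma~\ref{tame}, and set
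$$
\ell(T)=\begin{cases}CT(\log T)^{3/2}&\text{for }d=1,\\ CT(\log T)^{1/2}\log\log\log T&\text{for }d=2.\end{cases}
$$
For large $T$, there is $\cG'\subset\cG$ with $\mu(\cG')\ge1-T^{-2}$ such that, if $X\in\cG'$ and $Y(t)$ is a tame motion with $Y(0)=X$ on $B_{\ell(T)}$, then $Y(t)$ and $S_tX$ are $e^{-T}$-close on $B_T$ for $0\le t\le T$.
\end{proposition}

\subsection{Proof of Theorem~\ref{t3}}
{\it Step 1: The control and its cost}. Let $\Psi$ add $v$ to the velocity of each particle in $B_\ell$, where $\ell=\ell(T)$, and change nothing else. The density of $\Psi_*\mu$ is
$$
\rho=\exp\Bigl(\beta\sum_{\bar q_i\in B_\ell}\bigl(v\cdot p_i-\tfrac12|v|^2\bigr)\Bigr).
$$
Set $J(T)=\max(1,\beta,4\beta\xi|B_\ell|)$, and let $|v|^2J(T)\le1$. We integrate first over the velocities, and then use Jensen's inequality and~\eqref{ruelle}:
$$
\E\rho^2=\E\,e^{\beta|v|^2N(B_\ell)}\le e^{2\beta\xi|v|^2|B_\ell|}\le e^{|v|^2J(T)/2}\le1+|v|^2J(T).
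$$
This is~\eqref{cost}.

\medskip
{\it Step 2: The effect of the control}. Since $\|\rho\|_2\le2$, we have $\mu\{\Psi X\notin\cG'\}\le2T^{-1}$. So both $X$ and $\Psi X$ belong to $\cG'$ outside a set of measure $3T^{-1}$. For such an~$X$, let $Y(t)$ be the boost of the motion $S_tX$ by~$v$. It is tame, and $Y(0)=\Psi X$ on~$B_\ell$. By Proposition~\ref{cone}, the configurations $S_t\Psi X$ and $Y(t)$ are $e^{-T}$-close on~$B_T$. Furthermore, $Y(t)$ is obtained from $\tau_{tv}S_tX$ by adding $v$ to the velocities.

Let $f$ be a cylinder function. There is a ball~$B$, depending only on~$f$, such that
$$
|f(\tau_aS_t\Psi X)-f(\tau_{a+tv}S_tX)|\le C_f\bigl(|v|+e^{-T}\bigr)N(B)
$$
for $|a|\le1$ and $t\le T$, where $N(B)$ is evaluated at $\tau_{tv}S_tX$. That configuration has law~$\mu$. Taking the mean value, and using the boundedness of $f$ on the exceptional set, we get~\eqref{track}.

\medskip
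{\it Step 3: Conclusion}. The flow is thus controllable to translates, with
$$
J(T)\le CT(\log T)^{3/2}\quad(d=1),\qquad J(T)\le CT^2\log T\,(\log\log\log T)^2\quad(d=2).
$$
Theorem~\ref{t1} applies in both cases. Under the additional hypothesis in~(a), we have $\|M_Rg-\E g\|_2\le CR^{-1/2}$, and~\eqref{rate} follows from~\eqref{two} with $T=t$ and $R=(t^2/J(t))^{1/3}$. \qed

\subsection{Proof of Proposition~\ref{cone}}\label{s3.3}
For smooth potentials, it suffices to take $A=3$ and $\cG'=\cG$ and to use Proposition~\ref{smooth}. In the other cases, we write $\cD_k(\Gamma;X)$ for the domain of dependence of the motion $S_tX$. By Proposition~\ref{cluster}, it is enough to find $k$ with $T\le k\delta\le2T$ such that
\begin{equation}\label{goal}
\mu\{\cD_k(B_T;X)\not\subset B_{\ell(T)}\}\le CT^{-3}.
\end{equation}
Let us define
$$
\pi(k,r)=\mu\{\cD_k(B_1;X)\not\subset B_r\}.
$$

{\it Step 1: The case $d=1$}. Take $h=1$, $A=3$, and $k=\lceil T/\delta\rceil$. By Lemma~\ref{chains}(a), we have $\pi(1,r)\le T^{-7}$ for $r=C\log T$. Since $\mu$ is invariant in space and time, with probability at least $1-T^{-3}$ the inclusion
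$$
\cN\bigl(B(x,1);S_{i\delta}X\bigr)\subset B(x,r)
$$
holds for all $0\le i<k$ and all integers $|x|\le T^2$. In that case, $\cD_k(B_T;X)\subset B_{T+k(r+1)}$, which proves~\eqref{goal}.

\medskip
{\it Step 2: A renormalisation inequality}. It remains to treat hard spheres with $d=2$. The argument of Step~1 now loses too much, because it lets a perturbation meet a cluster of size $\log T$ at every step. The next lemma rules this out. Let $C_*$ be the constant in Lemma~\ref{decouple}, and set $\kappa_*=2(C_*+3)$.

\begin{lemma}\label{renorm}
There is $r_*>0$ with the following property. Let $r\ge r_*$ and $\kappa\ge\kappa_*$, and let $k,L\ge1$ be integers with $L\le e^r$, $Lk\delta\le2T$, and $7Lr\le T^2$. If $\pi(k,r)\le e^{-\kappa r}$, then
\begin{equation}\label{ren}
\pi(Lk,7Lr)\le e^{-\kappa Lr/2}+8e^{\kappa r/2}T^{-A}.
\end{equation}
\end{lemma}

\begin{proof}
For $0\le j,n\le L$ and $x\in\Z^2$, introduce the events
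$$
E_{j,n}=\{\cD_{jk}(B_1;X)\not\subset B_{1+(2j+4n)r}\},\qquad
F_x=\{\cD_k(B(x,1);X)\not\subset B(x,r)\},
$$
and let $P_n=\max_{j\le L}\mu(E_{j,n})$. Note that $\mu(F_x)=\pi(k,r)$ and $\pi(Lk,7Lr)\le P_L$. We shall bound $P_{n+1}$ in terms of~$P_n$.

Let $X\in E_{j,n+1}$, and let $i$ be the least integer in $[0,j]$ such that $X'=S_{(j-i)k\delta}X$ belongs to $E_{i,n+1}$. Since $E_{0,n+1}$ is empty, $i\ge1$. Put $R=1+(2i+4n+4)r$, so that $R\le7Lr$. By the minimality of~$i$, the set $\Gamma=\cD_{(i-1)k}(B_1;S_{k\delta}X')$ lies in $B_{R-2r}$, whereas
$$
\cD_k(\Gamma;X')=\cD_{ik}(B_1;X')\not\subset B_R .
$$
Hence some $k$-path for $X'$ leads from $B_{R-2r}$ to the complement of~$B_R$. Let $y$ be its last point in $B_{R-2r}$, and choose $x\in\Z^2$ with $|x-y|\le1$. Then
\begin{equation}\label{annulus}
R-2r-4\le|x|\le R-2r+1 .
\end{equation}
The part of the path that starts at $y$ shows that $X'\in F_x$. We also have $X'\in E_{i,n+1}\subset E_{i,n}$. By the invariance of~$\mu$, it follows that
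\begin{equation}\label{union}
P_{n+1}\le\sum_{i=1}^L\sum_x\mu(F_x\cap E_{i,n}),
\end{equation}
where $x$ runs over the lattice points satisfying~\eqref{annulus}. For large $r$, the number of terms is at most $CL^2r\le e^{3r}$.

By Proposition~\ref{cluster}, two configurations in $\cG$ that coincide on $B_{R-4r}$ belong to $E_{i,n}$ simultaneously. Likewise, within~$\cG$, the event $F_x$ is determined by the configuration in $B(x,r)$. For $r>5$, inequality~\eqref{annulus} shows that $B(x,r+1)$ does not meet $B_{R-4r}$. We can thus apply Lemma~\ref{decouple} to each term of~\eqref{union}:
$$
P_{n+1}\le e^{(C_*+3)r}\bigl(e^{-\kappa r}P_n+4T^{-A}\bigr)\le e^{-\kappa r/2}P_n+4e^{\kappa r/2}T^{-A}.
$$
Since $P_0\le1$ and $e^{-\kappa r/2}\le\frac12$, iteration gives~\eqref{ren}.
\end{proof}

{\it Step 3: Three changes of scale}. Set $\kappa_j=15^{2-j}\kappa_*$ for $j=0,1,2$, and $A=22\kappa_0$. Choose $h$ by Lemma~\ref{chains}(b) with $\kappa=\kappa_0$. Define
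$$
k_0=1,\quad r_0=\log\log\log T,\qquad k_{j+1}=L_jk_j,\quad r_{j+1}=7L_jr_j,
$$
where
$$
L_0=\Bigl\lceil\frac{\log\log T}{r_0}\Bigr\rceil,\qquad
L_1=\Bigl\lceil\frac{\log T}{r_1}\Bigr\rceil,\qquad
L_2=\Bigl\lceil\frac{T}{\delta k_2}\Bigr\rceil .
$$
For large $T$, the ratios $r_1/\log\log T$ and $r_2/\log T$ lie in $[7,14]$, and $L_j\le e^{r_j}$ for $j=0,1,2$. Moreover,
$$
T\le k_3\delta\le2T,\qquad r_3=7^3k_3r_0\le CTVr_0\le T^2 .
$$
The restrictions on the scales in Lemma~\ref{renorm} therefore hold for $j=0,1,2$. Since $r_j\le14\log T$, the last term of~\eqref{ren} is at most $8T^{-15\kappa_0}$ each time.

By the choice of $h$, we have $\pi(k_0,r_0)\le e^{-\kappa_0r_0}$. Applying the lemma for $j=0$ and then for $j=1$, we obtain
$$
\pi(k_{j+1},r_{j+1})\le e^{-\kappa_jr_{j+1}/14}+8T^{-15\kappa_0}\le e^{-\kappa_{j+1}r_{j+1}}.
$$
A third application gives $\pi(k_3,r_3)\le T^{-5}$. Covering $B_T$ by $CT^2$ unit balls, we arrive at~\eqref{goal} with $k=k_3$, provided that $\ell(T)\ge T+1+r_3$. This is so if the constant in the definition of $\ell(T)$ is large enough. \qed

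\section{Appendix}

\subsection{Velocities and occupation numbers}\label{s4.1}
\begin{proof}[Proof of Lemma~\ref{tame}]
Let $R=3T^2$, and let $\chi:\R^d\to[0,1]$ be a smooth function equal to $1$ on $B_R$ and to $0$ outside $B_{R+1}$, with $|\nabla\chi|\le2$. Put $H_i(t)=\chi(\bar q_i(t))e^{\beta|p_i(t)|^2/4}$. We claim that
\begin{equation}\label{max}
\E\sup_i\sup_{0\le t\le2T}H_i(t)\le CTR^d .
\end{equation}
The supremum is bounded by the sum over $i$ of $H_i(0)$, of $\int_0^{2T}|\dot H_i|\,\dd t$, and of the positive jumps of~$H_i$. The mean value of $\sum_iH_i(0)$ is at most $CR^d$. Outside collisions,
$$
|\dot H_i|\le CI_{B_{R+1}}(\bar q_i)\,|p_i|e^{\beta|p_i|^2/4}\bigl(1+|\dot p_i|\bigr).
$$
The force $\dot p_i$ depends only on the positions. By stationarity and~\eqref{force}, the mean value of $\sum_i|\dot H_i(t)|$ is at most $CR^d$. This proves~\eqref{max} for potentials.

For hard spheres, a collision with incoming velocities $p,p'$ increases $H_i$ by at most $I_{B_{R+1}}(\bar q_i)\,\omega(p,p')$, where $\omega=e^{\beta(|p|^2+|p'|^2)/4}$. For $s>0$, let $\Sigma_s(X)$ be the sum of $\omega(p_i,p_j)$ over the ordered pairs with $\bar q_i\in B_{R+2}$ that would touch within time $s$ under free motion. Given $q_i,p_i,p_j$, the admissible positions $q_j$ fill a volume at most $Cs|p_i-p_j|$. The bound on the two-point correlation function thus gives $\E\Sigma_s\le CsR^d$. Each collision is preceded by an interval of free flight of both particles. Hence the sum of the positive jumps does not exceed
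$$
\liminf_{n\to\infty}\sum_{0\le l\le2nT}\Sigma_{1/n}(S_{l/n}X),
$$
and~\eqref{max} follows from Fatou's lemma.

By~\eqref{max}, outside a set of measure $CTR^de^{-\beta(V-1)^2/4}$, all speeds in $B_R$ are at most $V-1$ up to time~$2T$. In that case, the particles found in a unit ball contained in $B_{2T^2}$ were, at the preceding time in $V^{-1}\Z$, in a single ball $B(x,3)$ with $x\in\Z^d\cap B_R$. By~\eqref{ruelle}, the probability that one of these balls holds more than $V^2$ particles at one of these times is at most $CTVR^de^{-V^2}$. For large~$K$, the sum of the two exceptional probabilities is less than~$T^{-A}$. Finally, a boost with $|v|\le1$ changes speeds by at most $1$ and positions by at most $2T\le T^2$.
\end{proof}

\subsection{Size of clusters}
\begin{lemma}\label{chains}
Let $\mu$ be a regular Gibbs measure.
\begin{itemize}
\item[\bf(a)] If $d=1$, then $\mu\{\cN(B_1;X)\not\subset B_r\}\le Ce^{-cr}$.
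\item[\bf(b)] For hard spheres and any $\kappa>0$, there is $h\in(0,1]$ such that $\mu\{\cN(B_1;X)\not\subset B_r\}\le e^{-\kappa r}$ for $r\ge14$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) If a chain leads from $B_1$ out of $B_r$, then one of the intervals $(1,r)$ and $(-r,-1)$ contains no empty subinterval of length~$4$. We consider the first; the second is treated in the same way. Place in it adjacent intervals $I_1,\dots,I_{2n+1}$ of length~$4$, with $n\ge cr$. Given the particles outside $I_2\cup I_4\cup\dots\cup I_{2n}$, the configurations in these even intervals are independent.

Let $\nu_j=N(I_{2j-1}\cup I_{2j+1})$. Stability implies that $\Phi\ge-2b$, so the energy of $k$ particles in $I_{2j}$ is at least $-bk(1+2\nu_j)$. The conditional probability that $I_{2j}$ is empty is therefore at least
$$
\exp\bigl(-z|I_{2j}|e^{\beta b(1+2\nu_j)}\bigr).
$$
By~\eqref{ruelle}, we have $\sum_j\nu_j\le Cn$ outside a set of measure~$e^{-n}$. In that case, $\nu_j\le2C$ for at least half of the indices, and the conditional probability that no even interval is empty is at most~$e^{-cn}$.

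(b) Erase the loops in a chain leading from $B_1$ out of~$B_r$. We obtain $j=\lceil(r-4)/3\rceil$ distinct particles, each linked to the next, the first of which is in~$B_4$. The distance between linked hard spheres lies in $[1,1+2h]$. The mean number of such sequences is thus at most $z|B_4|(Czh)^{j-1}$. Since $j-1\ge r/6$, it suffices to take $h$ small.
\end{proof}

\subsection{Decoupling for hard spheres}
Let $\cG\subset\Omega$ be a measurable set. We say that an event $E$ is \emph{determined by $U$ within $\cG$} if any two configurations in $\cG$ that coincide on $U$ either both belong to $E$ or both do not. The next inequality requires no decay of spatial correlations, which is why our result holds at every activity.

\begin{lemma}\label{decouple}
Let $\mu$ be a Gibbs measure of hard spheres with $d=2$. There is $C_*>0$, depending only on $z$ and~$M$, with the following property. Let $r\ge1$, and suppose that, within~$\cG$, an event $F$ is determined by $B(x,r)$ and an event $E$ by the complement of $B(x,r+1)$. Then
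$$
\mu(F\cap E)\le e^{C_*r}\bigl(\mu(F)\mu(E)+4\mu(\cG^c)\bigr).
$$
\end{lemma}

\begin{proof}
Let first $\cG=\Omega$. Denote by $Z_\eta(F)$ the unnormalised Gibbs weight of $F$ in $B(x,r+1)$ with exterior configuration~$\eta$. Let $Z(F)$ be the contribution of the configurations that have no particles in the shell $\Sigma=B(x,r+1)\setminus B(x,r)$. It does not depend on~$\eta$. Dropping all the constraints that involve particles in~$\Sigma$, we get
$$
Z(F)\le Z_\eta(F)\le e^{z|\Sigma|}Z(F).
$$
The same inequalities hold for $F=\Omega$. Hence the conditional probabilities of $F$ for any two exterior configurations differ by a factor of at most $e^{2z|\Sigma|}\le e^{C_*r}$. It follows that $\mu(F\cap E)\le e^{C_*r}\mu(F)\mu(E)$.

In the general case, take a Borel set $F_0\subset F\cap\cG$ with $\mu(F_0)=\mu(F\cap\cG)$. Let $\widetilde F$ consist of the configurations that coincide on $B(x,r)$ with an element of~$F_0$. This set is the preimage of an analytic set under restriction to $B(x,r)$, so it is measurable and depends only on that restriction. We have $F_0\subset\widetilde F\subset F\cup\cG^c$. Define $\widetilde E$ in the same way, and set $\e=\mu(\cG^c)$. Then
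$$
\mu(F\cap E)\le\mu(\widetilde F\cap\widetilde E)+\e\le e^{C_*r}\bigl(\mu(F)+\e\bigr)\bigl(\mu(E)+\e\bigr)+\e,
$$
which implies the required inequality.
\end{proof}

\end{document}
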